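\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sY}{\mathsf{Y}}
\DeclareMathOperator{\pa}{par}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sc}{Sc}

\begin{document}

\title{Clustering in preferential attachment graphs with two communities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
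We consider the preferential attachment graph with two symmetric communities. Each new node receives a uniform type and sends $m\geq 2$ edges. An endpoint is chosen with probability proportional to its degree plus $\delta$, multiplied by $1+\lambda$ if the types agree and by $1-\lambda$ otherwise. We determine exactly when the nodes can be clustered better than by chance. If $|\lambda|$ exceeds an explicit value $\lambda_c(m,\delta)$, then a polynomial-time algorithm succeeds with high probability from the unlabelled graph. If $|\lambda|\leq\lambda_c$, then no procedure succeeds, even when the arrival times are known. For $\delta\leq 0$, which includes the Barab\'asi--Albert rule, we have $\lambda_c=0$, so arbitrarily weak communities can be found. The algorithm searches a small family of candidates for one that agrees with some withheld edges, and a union bound certifies the result. We also show that $|\lambda|$ can be estimated consistently for all $\delta>0$, even where clustering is impossible.
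\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}

In a preferential attachment graph, nodes arrive one at a time and favour neighbours of high degree~\cite{BA}. A community structure is obtained by giving each node a type and letting the attachment rule depend on the types. Such a model was studied by J.~Jordan~\cite{Jordan}, and the problem of recovering the types from the graph was raised by B.~Hajek and S.~Sankagiri~\cite{HS}. We work with its symmetric two-community version, and allow an affine rule. The rule of~\cite{HS} corresponds to $\delta=0$.

\begin{definition}[CPA$(m,\delta,\lambda)$]
Let $m\geq 2$ be an integer, $\delta>-m$ and $\lambda\in(-1,1)$. The types $\sigma_1,\sigma_2,\dots$ are independent and uniform on $\{-1,1\}$. The graph $G_1$ consists of node $1$ with $m$ loops, so that its degree is $2m$. The \emph{weight} of $v$ at time $t$ is $w_t(v)=\deg_{G_t}(v)+\delta$. To form $G_{t+1}$, node $t+1$ sends $m$ edges to its \emph{parents} $\pa_1(t+1),\dots,\pa_m(t+1)$. These are chosen independently in $\{1,\dots,t\}$, node $v$ having probability proportional to
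\[
w_t(v)\,(1+\lambda\sigma_{t+1}\sigma_v)\, .
\]
\end{definition}

We say that the edge in \emph{slot} $j$ of $t$ \emph{points to} $\pa_j(t)$, and that $t$ is a \emph{child} of $\pa_j(t)$. The loops point to node $1$. The quality of a coloring $\hat\sigma\in\{-1,1\}^n$ is measured by its overlap
\[
\ov(\hat\sigma)=\frac1n\Big|\sum_{v=1}^n\hat\sigma_v\sigma_v\Big|\, .
\]
Up to exchanging the two colors, a fraction $(1+\ov(\hat\sigma))/2$ of the nodes is colored correctly.

The guarantees proved in~\cite{HS} rely on degrees growing at different rates in different communities. In the symmetric model the rates are equal, and the message-passing algorithm of~\cite{HS}, which also applies there, is supported by a heuristic derivation and by simulations. For which parameters can the overlap be kept away from zero? Can this be done efficiently? We ask these questions in two settings:
\begin{itemize}
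\item \emph{Time-labelled CPA}: the graph $G_n$ is observed with the arrival time of each node, as in~\cite{HS};
\item \emph{Unlabelled CPA}: one observes only the isomorphism class of the undirected multigraph $G_n$.
\end{itemize}
The types are hidden in both, and the parameters do not depend on $n$.

\subsection{Main results}

Define $\lambda_c\geq0$ by
\begin{equation}\label{eq:threshold}
\lambda_c^2=\frac{\max(\delta,0)}{2\left(m(m+\delta)+\sqrt{m(m-1)(m+\delta)(m+\delta+1)}\right)}\, .
\end{equation}
In Section~\ref{sec:local}, we show that the neighbourhood of a typical node is asymptotically a tree whose law does not depend on $\lambda$, and along which the types form a Markov chain. The number $\lambda_c^{-2}$ is the growth rate of this tree. Sections~\ref{sec:below} and~\ref{sec:above} contain the following results.\footnote{An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$. Constants may always depend on $m,\delta,\lambda$.}
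\begin{enumerate}
\item[(i)] If $|\lambda|>\lambda_c$, then a polynomial-time algorithm, given the unlabelled graph, has overlap bounded away from zero with high probability (Theorem~\ref{thm:possible}).
\item[(ii)] If $|\lambda|\leq\lambda_c$, then the overlap of every estimator tends to zero in probability, even in the time-labelled setting (Theorem~\ref{thm:impossible}).
\item[(iii)] If $\delta>0$, then $|\lambda|$ can be estimated consistently from the unlabelled graph, whatever its value (Theorem~\ref{thm:estimation}).
\end{enumerate}
Thus the threshold is the same with or without time labels, and with or without a limit on computation. In the symmetric two-community model of~\cite{HS}, clustering is possible for every $\lambda\neq0$ as soon as $m\geq2$.

Our starting point is the clustering argument of A.~Ben-Hamou and V.~Velona~\cite{BV} for a recursive tree with two communities. They search for a coloring with many monochromatic edges. A Chernoff bound along the growth of the tree, followed by a union bound, shows that any such coloring is correlated with the truth. Since the union bound runs over $2^n$ colorings, the argument requires strongly separated communities.

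We make this argument sharp by reducing the number of candidates. Suppose that the types of a fraction $\eta$ of the nodes were revealed. When $|\lambda|>\lambda_c$, a linear function of these types predicts the others, with an accuracy that does not deteriorate as $\eta\to0$. No type is actually revealed, but this shows that a good predictor lies in a known subspace of dimension about $\eta n$. After rounding, the subspace yields only $e^{O(\eta\log(1/\eta))n}$ candidates. A small linear number of withheld edges is then enough to test all of them at once, and a semidefinite program finds one that passes the test.

The absence of time labels creates a further difficulty: a candidate could pass the test by predicting arrival times instead of types. To prevent this, we withhold only edges whose surroundings show that they were probably created near time $n$.

\subsection{Open questions}

\begin{enumerate}
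\item Our lower bound on the overlap is not explicit. What is the optimal overlap, and does the message-passing algorithm of~\cite{HS} attain it?
\item With many communities, is there a range of parameters where clustering is possible but computationally hard?
\item What is the threshold when the weight is a sublinear function of the degree?
\end{enumerate}

\subsection{Related work}

For the sparse stochastic block model with two symmetric communities, the clustering threshold was predicted in~\cite{DKMZ} and established in~\cite{MNS1,MNS2,Massoulie}. Statements (i) and (ii) are the counterpart of that result for preferential attachment, and our proof of (ii) follows the scheme of~\cite{MNS1}. Statement (iii) marks a difference, since the parameters of the block model cannot be estimated below the threshold~\cite{MNS1}.

Less is known for growing graphs. Recursive trees with communities were introduced in~\cite{BFFN}, and a balanced version was analysed in~\cite{BV}. The union bound used there goes back to~\cite{BMNN}. We also take from~\cite{BV} the idea behind (iii), which is to count simultaneous edges with a common endpoint. The structure of multi-type preferential attachment is studied in~\cite{Jordan,ABBP,BBC}, and further work on communities in growing networks includes~\cite{CX,WX}. To our knowledge, neither the possibility nor the impossibility of clustering had been proved in the symmetric model for any $\lambda\neq0$.

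For $\lambda=0$, the local limit is the P\'olya point tree of~\cite{BBCS}, see also~\cite{GHHR}. The right-hand side of~\eqref{eq:threshold} is its critical percolation probability, computed by Hazra, van der Hofstad and Ray~\cite{HHR}. Proposition~\ref{prop:growth} is a version of their result, which we prove in the form needed here.

Several ingredients of the algorithm have a history. Flow-weighted estimators on trees come from~\cite{EKPS}, building on~\cite{Lyons}, and reconstruction from heavily erased data is studied in~\cite{JM}. Block models with a few revealed types appear in~\cite{KMS}, and validation on withheld edges in~\cite{HopS}. Semidefinite programs and low-dimensional subspaces are used at the threshold of the block model in~\cite{DDNS} and~\cite{MRW}, respectively. Truncated Gaussian rounding is as in~\cite{CW}, and the peeling of an attachment graph as in~\cite{SMGS}.

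\section{The local structure}\label{sec:local}

Throughout, we write
\[
\alpha=m+\delta\, ,\qquad \beta=2m+\delta\, ,\qquad \chi=\frac m\beta\in(0,1)\, ,
\]
so that $1-\chi=\alpha/\beta$. A new node has weight $\alpha$, and the total weight at time $t$ is $\beta t$. Let $\cF_t$ be the history up to time $t$, types included, and let
\[
U_t=\sum_{v\leq t}w_t(v)\sigma_v\, ,\qquad x_t=\frac{U_t}{\beta t}\in[-1,1]\, .
\]
Given $\cF_t$ and $\sigma_{t+1}$, an edge of node $t+1$ points to $v$ with probability
\begin{equation}\label{eq:step}
\frac{w_t(v)(1+\lambda\sigma_{t+1}\sigma_v)}{\beta t\,(1+\lambda\sigma_{t+1}x_t)}\, .
\end{equation}
Hence the probability of a configuration $(\sigma,G)$ of size $n$ is proportional to
\begin{equation}\label{eq:likelihood}
\Pi(G)\,e^{-\Psi(\sigma,G)}\prod_{t=2}^n\prod_{j=1}^m\big(1+\lambda\sigma_t\sigma_{\pa_j(t)}\big)\, ,
\end{equation}
where
\[
\Pi(G)=\prod_{t=2}^n\prod_{j=1}^m w_{t-1}(\pa_j(t))\qquad\text{and}\qquad \Psi(\sigma,G)=m\sum_{t=1}^{n-1}\log(1+\lambda\sigma_{t+1}x_t)\, .
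\]

We now describe the limiting tree $\T$. Each vertex has a birth time in $(0,1)$, and that of the root $o$ is uniform. Any other vertex is of kind $\sO$ or $\sY$, according to whether it is older or younger than the neighbour from which it is reached. A vertex born at time $a$ independently produces the following offspring.
\begin{itemize}
\item For each of its $m$ slots, it has a parent of kind $\sO$, whose birth time has density $(1-\chi)y^{-\chi}a^{\chi-1}$ on $(0,a)$. For a vertex of kind $\sY$, the slot through which it was reached is skipped.
\item It has children of kind $\sY$, born at the jumps of a pure birth process on $(a,1)$. After $k$ jumps, the rate at time $y$ is $\chi(\alpha'+k)/y$, where $\alpha'=\alpha+1$ for kind $\sO$ and $\alpha'=\alpha$ otherwise. Each child uses a uniform slot.
\end{itemize}
Given the tree, the type of $o$ is uniform, and each edge independently joins equal types with probability $(1+\lambda)/2$. We write $\T_\ell$ for the set of vertices at distance $\ell$ from $o$. In $G_n$, the birth time of node $t$ is $t/n$.

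\begin{theorem}\label{thm:local}
Fix $\ell\geq1$ and let $u,u'$ be independent uniform nodes of $G_n$. With high probability, the balls of radius $\ell$ around $u$ and $u'$ are disjoint trees. Together with their types, slots and birth times, they converge in distribution to the balls of radius $\ell$ in two independent copies of $\T$.
\end{theorem}

We first check that the communities become balanced.

\begin{lemma}\label{lem:balance}
Almost surely, $x_t\to0$. In particular, if $\varepsilon_n\to0$ slowly enough, then the event
\[
\cB_n=\Big\{|U_t|\leq\varepsilon_nn\ \text{ and }\ \Big|\sum_{s\leq t}\sigma_s\Big|\leq\varepsilon_nn\ \text{ for all }t\leq n\Big\}
\]
holds with high probability.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:balance}]
We have $|U_{t+1}-U_t|\leq\beta$ and, by~\eqref{eq:step},
\[
\E[U_{t+1}-U_t\,|\,\cF_t]=\frac m2\left(\frac{x_t+\lambda}{1+\lambda x_t}+\frac{x_t-\lambda}{1-\lambda x_t}\right)=mx_t\,\frac{1-\lambda^2}{1-\lambda^2x_t^2}\, .
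\]
Therefore $\E[U_{t+1}^2]\leq(1+2\chi/t)\E[U_t^2]+\beta^2$. Since $\chi<1$, this gives $\E[x_t^2]=O(t^{-\gamma})$ for some $\gamma>0$. By the Borel--Cantelli lemma, $x_t\to0$ along $t=\lceil k^{2/\gamma}\rceil$, and the bound on the increments of $U_t$ extends this to all $t$. The condition on $\sum\sigma_s$ follows from the law of large numbers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $V$ be the set of nodes within distance $\ell$ of one of the two roots. The \emph{pattern} is the graph formed by all edges that point to $V$, with its roots, slots, types and birth times. It determines the two balls. Its \emph{shape} is obtained by forgetting the birth times, except for the order of the children of each vertex.

Fix a shape that can occur for two copies of $\T$. It has $k$ vertices and $k-2$ edges, for some $k$. For $v\in V$, let $C(v)$ be its set of children and $k_v=|C(v)|$. Write $z^{(j)}=z(z+1)\cdots(z+j-1)$. We claim that, for two copies of $\T$, this shape with birth times $(a_v)$ has density
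\begin{equation}\label{eq:density}
\varrho(a)=2^{-k}\prod_{\text{edges }vw}(1+\lambda\sigma_v\sigma_w)\ \prod_{v\in V}\Big(\frac{\alpha^{(k_v)}}{\beta^{k_v}}\,a_v^{\chi\alpha}\prod_{w\in C(v)}a_w^{\chi-1}\Big)\, .
\end{equation}
Indeed, the birth process started at time $a$ jumps exactly at $y_1<\dots<y_j$, with prescribed slots, with density $\beta^{-j}(\alpha')^{(j)}a^{\chi\alpha'}\prod_iy_i^{\chi-1}$. This is the factor of $v$ in~\eqref{eq:density} when $v$ is a root or of kind $\sY$. If $v$ is of kind $\sO$ and is reached from $w$, we take $j=k_v-1$ and $\alpha'=\alpha+1$, and multiply by the density $(\alpha/\beta)a_v^{-\chi}a_w^{\chi-1}$ of its birth time. This gives the same factor.

Now fix $\varepsilon>0$ and distinct arrival times $na_v\geq\varepsilon n$ compatible with the shape, and let $E$ be the event that this is the pattern in $G_n$. Once the roots and the $k$ types are as prescribed, $E$ says that each of the $k-2$ listed slots points to its listed target, and that every other slot avoids $V$. Let $\widetilde\P$ be the law of the process with these $k$ types fixed, in which each successive edge is drawn conditionally on meeting its requirement. Let $K$ be the product of the conditional probabilities of these requirements. For any event $A$ concerning $(\sigma,G_n)$, we have
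\begin{equation}\label{eq:forced}
\P(E\cap A)=n^{-2}2^{-k}\,\widetilde\E[K\ind_A]\, .
\end{equation}

Under $\widetilde\P$, the weights of the nodes of $V$ are bounded deterministic functions of time. By~\eqref{eq:step} and since $|\lambda|<1$, the quantity $n^{k-2}K$ is bounded above and below by positive constants for large $n$. On $\cB_n$, a listed edge from $w$ to $v$ contributes to $K$ the factor
\[
(1+o(1))\,\frac{(\alpha+i)(1+\lambda\sigma_v\sigma_w)}{\beta na_w}\, ,
\]
where $i$ is the number of earlier children of $v$. The other slots together contribute
\[
\exp\Big(-\chi\sum_{v\in V}\sum_{t=na_v}^{n-1}\frac{w_t(v)(1+\lambda\sigma_{t+1}\sigma_v)}{t}+o(1)\Big)=(1+o(1))\prod_{v\in V}\Big(a_v^{\chi\alpha}\prod_{w\in C(v)}a_w^{\chi}\Big)\, ,
\]
because summation by parts shows that the terms containing $\sigma_{t+1}$ add up to $O(\varepsilon_n)$. Also,~\eqref{eq:forced} gives $\widetilde\P(\cB_n^c)\leq Cn^k\P(E\cap\cB_n^c)$. Uniformly in the arrival times, we obtain
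\[
\big|\P(E)-n^{-k}\varrho(a)\big|\leq o(n^{-k})+C\,\P(E\cap\cB_n^c)\, .
\]
The events $E$ are disjoint, so the sum of these errors over all arrival times is $o(1)$. The densities~\eqref{eq:density} have total mass one over all shapes. Taking $\varepsilon$ small and a large finite set of shapes concludes the proof.
\end{proof}

Let $\psi$ be a bounded function of a ball of fixed radius, almost everywhere continuous in the birth times. Computing two moments with Theorem~\ref{thm:local} gives
\begin{equation}\label{eq:lln}
\frac1n\sum_{v=1}^n\psi(G_n,v)\overset{\P}{\longrightarrow}\E[\psi(\T,o)]\, .
\end{equation}
This remains true if the nodes carry additional i.i.d.\ marks. Let $w(o)$ be the degree of $o$ plus $\delta$. Its mean given the birth time $a$ is $\alpha a^{-\chi}$, so $\E[w(o)]=\beta$, which is also the average weight in $G_n$. Applying~\eqref{eq:lln} to $\min(w_n(v),D)$, we get
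\begin{equation}\label{eq:ui}
\frac1n\sum_{v=1}^n(w_n(v)-D)_+\overset{\P}{\longrightarrow}\E[(w(o)-D)_+]\, ,
\end{equation}
and the limit tends to $0$ as $D\to\infty$. In particular, the largest weight is $o(n)$ in probability. By Theorem~\ref{thm:local}, so is the number of nodes with a repeated parent.

The next result explains the value of $\lambda_c$.

\begin{proposition}\label{prop:growth}
\begin{enumerate}
\item[$(i)$] If $\delta>0$, then $\lambda_c^{2\ell}\,\E|\T_\ell|\to0$ as $\ell\to\infty$.
\item[$(ii)$] For each $p\in(\lambda_c^2,1]$ there is $c_1>0$ with the following property. Let $v$ be a parent produced by a vertex with a given birth time in $[1/2,1]$. Keep each edge of the subtree generated by $v$ independently with probability $p$. Then the cluster of $v$ is infinite with probability at least $c_1$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
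Put $\epsilon_\sO=-1$ and $\epsilon_\sY=1$. The children of a vertex born at time $a$ have intensity $\chi\alpha'a^{-\chi}y^{\chi-1}dy$. Therefore a vertex of kind $i$ born at time $a$ produces offspring of kind $j$, born at time $y=ae^{\epsilon_js}<1$ with $s>0$, with intensity
\[
M_{ij}\,(y/a)^{1/2}e^{-(1/2-\chi)s}\,ds\, ,\qquad\text{where}\quad M=\frac1\beta\begin{pmatrix}m\alpha&m(\alpha+1)\\(m-1)\alpha&m\alpha\end{pmatrix}
\]
and the kinds are listed in the order $\sO,\sY$. The largest eigenvalue of $M$ is
\[
\rho=\frac{m\alpha+\sqrt{m(m-1)\alpha(\alpha+1)}}{\beta}\, ,
\]
with a positive right eigenvector $\varphi$. For $A\in(0,\infty]$, let $\nu_A=\rho\int_0^Ae^{-(1/2-\chi)s}ds$. Since $1/2-\chi=\delta/(2\beta)$, we have $\nu_A\uparrow\nu_\infty=\lambda_c^{-2}$, which is infinite when $\delta\leq0$.

Assume $\nu_A<\infty$. Let $(J_k)$ be the Markov chain with transition probabilities $M_{ij}\varphi_j/(\rho\varphi_i)$. Independently, let $(s_k)$ be i.i.d.\ with density proportional to $e^{-(1/2-\chi)s}$ on $(0,A)$, and set $W_k=\sum_{l=1}^k\epsilon_{J_l}s_l$. Start from a vertex of kind $i$ born at time $a$, and count the paths of $k$ generations whose steps satisfy $s<A$ and whose birth times lie in a given set $O\subset(0,1)^k$. Multiplying the intensities, their expected number is
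\begin{equation}\label{eq:many}
\nu_A^k\ \E_i\Big[\frac{\varphi_i}{\varphi_{J_k}}\,e^{W_k/2}\,\ind_{\{(ae^{W_1},\dots,ae^{W_k})\in O\}}\Big]\, .
\end{equation}
The diagonal entries of $M$ are equal, so the chain $(J_k)$ is symmetric. Hence $W_k/\sqrt k$ converges to a centred non-degenerate Gaussian. Moreover, along the visits of $J$ to $\sO$, the process $W$ is a centred non-degenerate random walk, so $\sup_kW_k=\infty$ almost surely.

For $(i)$, take $A=\infty$. The offspring intensity of the root is at most that of a vertex of kind $\sO$, so
\[
\lambda_c^{2\ell}\,\E|\T_\ell|\leq C\int_0^1a^{-1/2}\,\P_\sO\big(ae^{W_k}<1\text{ for all }k\leq\ell\big)\,da\, ,
\]
which tends to $0$ by dominated convergence.

For $(ii)$, choose $A<\infty$ with $p\nu_A>1$, and let $I=[e^{-3Ak},e^{-Ak}]$ for a large $k$. For a vertex born at $a\in I$, let $N$ count the vertices $k$ generations further that are born in $I$ and are joined to it by kept edges with steps $s<A$. Paths with such steps stay in $(e^{-4Ak},1)$. At least one of the events $\{0\leq W_k\leq k^{2/3}\}$ and $\{-k^{2/3}\leq W_k\leq0\}$ implies $ae^{W_k}\in I$, and both have probability tending to $1/2$. By~\eqref{eq:many}, we can fix $k$ so that $I\subset(0,1/2)$ and
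\[
\E[N]\geq C^{-1}(p\nu_A)^ke^{-k^{2/3}}\geq2
\]
for all $a\in I$ and both kinds.

Vertices born after $e^{-4Ak}$ have offspring numbers with uniformly bounded second moments. Thus $\E[N^2]\leq C'$ uniformly, and for $z=1-1/C'$ we get
\[
\E[z^N]\leq1-2(1-z)+C'(1-z)^2/2\leq z\, .
\]
Iterating the construction gives a multi-type branching process whose extinction probability is at most $z$. Finally, $v$ is born in $I$ with probability bounded away from zero.
\end{proof}

We end this section by showing that the term $\Psi$ in~\eqref{eq:likelihood} is insensitive to small modifications.

\begin{lemma}\label{lem:stable}
Fix $a\in(0,1)$ and let $n$ be large. Let $(\sigma,G)$ satisfy $\cB_n$, and let $(\sigma',G')$ be a configuration that agrees with it up to time $an$. Suppose that $\sigma'$ differs from $\sigma$ in at most $k$ places, and that the sequence $\Delta_t=U'_t-U_t$ has total variation at most $k$. Then
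\[
|\Psi(\sigma',G')-\Psi(\sigma,G)|\leq C_a\,k\,(\varepsilon_n+k/n)\, .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
Only terms with $t\geq an-1$ are affected, and for these $|x_t|+|x'_t|=O(\varepsilon_n+k/n)$. The difference between the two logarithms of index $t$ is $\lambda\sigma_{t+1}\Delta_t/(\beta t)$ plus an error. The error is $O((\varepsilon_n+k/n)k/n)$ if $\sigma'_{t+1}=\sigma_{t+1}$, and $O(\varepsilon_n+k/n)$ for the at most $k$ other indices. The sequence $\Delta_t/t$ has supremum and total variation $O(k/n)$, so summation by parts bounds the sum of the main terms by $O(\varepsilon_nk)$.
\end{proof}

\section{Inference and clustering below the threshold}\label{sec:below}

\subsection{Inference}

Let $Z_n$ be the number of triples $(t,j,j')$ with $2\leq t\leq n$, $j<j'$ and $\pa_j(t)=\pa_{j'}(t)$. This is the number of pairs of parallel edges other than loops, so it can be read from the unlabelled graph. The following result turns it into a consistent estimator of $|\lambda|$, for known $m$ and $\delta$.

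\begin{theorem}\label{thm:estimation}
For all $\delta>0$ and $\lambda\in(-1,1)$,
\[
\frac{Z_n}{\log n}\overset{\P}{\longrightarrow}\binom m2\frac{\alpha^2+m}{\beta\delta}\,(1+\lambda^2)\, .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:estimation}]
Let $Y_t=\sum_vw_t(v)^2$ and $y=(\alpha^2+m)/(1-2\chi)$. By~\eqref{eq:step},
\begin{align}
\E[Z_{t+1}-Z_t\,|\,\cF_t]&=\binom m2\big(1+\lambda^2+O(|x_t|)\big)\frac{Y_t}{\beta^2t^2}\, ,\label{eq:Z}\\
\E[Y_{t+1}-Y_t\,|\,\cF_t]&=\alpha^2+m+\big(2\chi+O(|x_t|+1/t)\big)\frac{Y_t}{t}\, .\label{eq:Y}
\end{align}
For small $\varepsilon>0$, Lemma~\ref{lem:balance} provides $t_0$ such that the events $E_t=\{|x_s|\leq\varepsilon\text{ for }t_0\leq s<t\}$ satisfy $\P(E_\infty)\geq1-\varepsilon$. Since $2\chi<1$, the recursion~\eqref{eq:Y} gives $\limsup\E[Y_t\ind_{E_t}]/t\leq y+O(\varepsilon)$.

In $\T$, the mean of $w(o)(w(o)+1)$ given the birth time $a$ is $\alpha(\alpha+1)a^{-2\chi}$. Integrating and subtracting $\beta$ gives $\E[w(o)^2]=y$. By~\eqref{eq:lln} and truncation, $\E[(y-Y_t/t)_+]\to0$. Combining the two bounds,
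\[
\limsup_{t\to\infty}\E\big[|Y_t/t-y|\,\ind_{E_t}\big]=O(\varepsilon)\, .
\]
As $\varepsilon$ is arbitrary, Markov's inequality shows that $\sum_{t<n}Y_t/t^2\sim y\log n$ in probability.

Let $A_n$ be the sum of~\eqref{eq:Z} over $t<n$. Since $y/\beta^2=(\alpha^2+m)/(\beta\delta)$, the ratio $A_n/\log n$ has the stated limit. The martingale $Z_n-A_n$ has predictable quadratic variation at most $m^2A_n$, so $Z_n/A_n\to1$ by the strong law for martingales.
\end{proof}

\subsection{Clustering}

\begin{theorem}\label{thm:impossible}
Assume that $|\lambda|\leq\lambda_c$. For every estimator $\hat\sigma$, possibly randomised, based on the time-labelled graph, we have $\ov(\hat\sigma)\to0$ in probability.
\end{theorem}

We use the following bound of Evans, Kenyon, Peres and Schulman~\cite[Theorem 1.3]{EKPS}. On a fixed locally finite tree with root $o$, let the types be generated as on $\T$, and let $W$ be the set of vertices at distance $\ell$ from $o$. Then
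\begin{equation}\label{eq:ekps}
\big(\E\big|\E[\sigma_o\,|\,\sigma_W]\big|\big)^2\leq2\lambda^{2\ell}|W|\, .
\end{equation}
The case $\lambda<0$ reduces to $\lambda>0$ by reversing the types at odd distance from $o$.

\begin{proof}[Proof of Theorem~\ref{thm:impossible}]
If $\lambda=0$, the graph is independent of the types, so we may assume $\delta>0$. Let $u,u'$ be independent uniform nodes and let $V$ be the set of nodes at distance less than $\ell$ from $u$. With high probability $u'\notin V$, whence
\[
\E[\ov(\hat\sigma)^2]=\E[\hat\sigma_u\hat\sigma_{u'}\sigma_u\sigma_{u'}]\leq\E\big|\E[\sigma_u\,|\,G_n,u,\sigma_{V^c}]\big|+o(1)\, .
\]
Suppose that $\cB_n$ holds, and that the ball of radius $\ell$ around $u$ is a tree with at most $k$ nodes, all born after time $a$. By Theorem~\ref{thm:local}, the probability of this is arbitrarily close to $1$ for large $n$, if $k$ is large and $a>0$ is small.

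Changing the types in $V$ modifies $(U_t)$ by a sequence of total variation at most $2\sum_{v\in V}w_n(v)=O(k)$. By Lemma~\ref{lem:stable}, it changes $\Psi$ by $o(1)$. By~\eqref{eq:likelihood}, the conditional law of $\sigma_V$ is then, up to a factor $1+o(1)$, proportional to the product of $1+\lambda\sigma_v\sigma_w$ over the edges meeting $V$. This is the law of the Markov chain on the ball given its values at distance $\ell$. Using Theorem~\ref{thm:local} again, followed by~\eqref{eq:ekps} and Jensen's inequality, we get
\[
\limsup_{n\to\infty}\E[\ov(\hat\sigma)^2]\leq\big(2\lambda^{2\ell}\,\E|\T_\ell|\big)^{1/2}\, .
\]
By Proposition~\ref{prop:growth}$(i)$, the right-hand side tends to $0$ as $\ell\to\infty$.
\end{proof}

\section{Clustering in unlabelled CPA}\label{sec:above}

We now come to the main result.

\begin{theorem}\label{thm:possible}
Assume that $|\lambda|>\lambda_c$. There exist $\varepsilon>0$ and a randomised polynomial-time algorithm, both depending only on $(m,\delta,\lambda)$, such that the output $\hat\sigma$ of the algorithm on the unlabelled graph satisfies
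\[
\P\big(\ov(\hat\sigma)\geq\varepsilon\big)\underset{n\to\infty}{\longrightarrow}1\, .
\]
\end{theorem}

First, the direction of the edges can be recovered. Repeatedly remove a node of degree $m$, and declare its remaining edges to be the ones it sent. This is correct because a node has degree larger than $m$ as long as one of its children remains. It continues until only node $1$ is left, because the youngest remaining node always has degree $m$. We then number the edges sent by each node at random. The law of the model is invariant under such a renumbering, so we may assume that the maps $\pa_1,\dots,\pa_m$ are observed. Arrival times will appear only in the analysis.

The construction depends on positive integers $r,\ell,L$ and on numbers $\theta,\eta,p,c\in(0,1)$, all independent of $n$.

\medskip\noindent\emph{The test.}
The \emph{chain} of a node $t$ consists of $t_0=t$ and $t_i=\pa_1(t_{i-1})$ for $1\leq i\leq r$. We call $t$ a \emph{tip} if its $m$ parents are distinct, no edge points to $t_0$, and exactly one edge points to each of $t_1,\dots,t_r$. Following the unique incoming edges shows that a node lies on the chain of at most one tip.

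Each node tosses a coin with probability $\theta$ of heads, and $\cH$ is the set of tips that obtain heads. For $t\in\cH$, let $v_t=\pa_2(t)$. Let $G^-$ be the graph obtained from $G_n$ by removing the edge in slot $2$ of every $t\in\cH$. Writing $\langle\cdot\rangle$ for the average over $t\in\cH$, the \emph{score} of a real function $f$ on the nodes is
\[
\Sc(f)=\sgn(\lambda)\Big(\big\langle f(t)f(v_t)\big\rangle-\big\langle f(t)\big\rangle\big\langle f(v_t)\big\rangle\Big)\, .
\]
For a coloring, this is a centred and rescaled count of the monochromatic withheld edges.

\medskip\noindent\emph{The candidates.}
Let $d$ be the graph distance in $G^-$. A node $u$ is \emph{good} if its ball of radius $\ell$ in $G^-$ is a tree and carries a unit flow from $u$ to the nodes at distance $\ell$, such that the amount $\mu_u(w)$ passing through $w$ satisfies
\begin{equation}\label{eq:flow}
0\leq\mu_u(w)\leq p^{d(u,w)}/c\qquad\text{for all $w$ in the ball.}
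\end{equation}
Among such flows we take the one of least Euclidean norm, which depends only on the ball and is found by convex quadratic programming.

Let $S$ contain each node independently with probability $\eta$. Define a matrix $B$, with rows indexed by all nodes and columns indexed by $S$, by
\[
B_{uw}=\eta^{-1}\lambda^{-\ell}\mu_u(w)\qquad\text{if $u$ is good and $d(u,w)=\ell$,}
\]
and $B_{uw}=0$ otherwise. For $x\in\R$, let $[x]=\sgn(x)\min(\lfloor L|x|\rfloor/L,\,L)$. Applying this rounding to each coordinate, the set of candidates is
\[
\cC=\big\{[Bz]\,:\,z\in\R^S\big\}\, .
\]
The correlation of a candidate $g$ with the types will be measured by
\[
b(g)=\frac1{\beta n}\sum_{v=1}^nw_n(v)\,g(v)\,\sigma_v\, .
\]

Theorem~\ref{thm:possible} rests on two propositions. The first provides a function of high score in the range of $B$. The second says that every candidate of high score is correlated with the types.

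\begin{proposition}\label{prop:signal}
Assume that $|\lambda|>\lambda_c$. There exist $p,c,\theta_0\in(0,1)$ and $\Lambda,r_0<\infty$ with the following property. For all $r\geq r_0$, $\theta\in(0,\theta_0]$ and $\eta\in(0,1)$, there is $\ell$ such that, with high probability, the function $f=B\sigma_S$ satisfies
\[
\Sc(f)\geq\frac{|\lambda|c}{2}\qquad\text{and}\qquad\big\langle f(t)^4+f(v_t)^4\big\rangle\leq\Lambda\, .
\]
\end{proposition}

\begin{proposition}\label{prop:union}
For all $L,r_0\geq1$ and $\kappa,\theta_0>0$, there exist $r\geq r_0$, $\theta\in(0,\theta_0]$ and $\eta\in(0,1)$ such that, for any choice of $p,c,\ell$, with high probability,
\[
\Sc(g)\leq2L\,|b(g)|+\kappa\qquad\text{for all }g\in\cC\, .
\]
\end{proposition}

Let us first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:possible}]
Take $p,c,\theta_0,\Lambda,r_0$ from Proposition~\ref{prop:signal}. Set $\kappa=|\lambda|c/10$ and choose $L\geq(8+24\Lambda)/\kappa$. Then take $r,\theta,\eta$ from Proposition~\ref{prop:union}, and finally $\ell$ from Proposition~\ref{prop:signal}.

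For a positive semidefinite matrix $R$ indexed by $S$, with unit diagonal, put $\Gamma=BRB^\top$ and
\[
\Phi(R)=\frac{\sgn(\lambda)}{|\cH|^2}\sum_{s,t\in\cH}\big(\Gamma_{t,v_t}-\Gamma_{t,v_s}\big)-\frac8L\big\langle1+3\Gamma_{t,t}^2+3\Gamma_{v_t,v_t}^2\big\rangle\, .
\]
By Proposition~\ref{prop:signal}, we have $\Phi(\sigma_S\sigma_S^\top)\geq4\kappa$ with high probability. The function $\Phi$ is a concave quadratic with polynomially bounded coefficients. Maximising it is a semidefinite program, which can be solved to additive accuracy $\kappa$ in polynomial time. With high probability, we thus find $R$ with $\Phi(R)\geq3\kappa$.

Let $z$ be a centred Gaussian vector with covariance $R$, and let $g=[Bz]\in\cC$. Since $|[x]|\leq|x|$ and $|[x]-x|\leq(1+x^2)/L$, we have
\[
\big|[x][y]-xy\big|\leq\frac{|x|(1+y^2)+|y|(1+x^2)}L\leq\frac4L(1+x^4+y^4)\, .
\]
The fourth moment of $(Bz)_u$ is $3\Gamma_{u,u}^2$. Averaging over $z$ only, we get $\E_z[\Sc(g)]\geq\Phi(R)\geq3\kappa$. As $\Sc(g)\leq2L^2$, the score is at least $2\kappa$ with probability at least $\kappa/(2L^2)$. We draw $n$ independent copies of $z$ and keep the candidate $g$ of highest score. With high probability $\Sc(g)\geq2\kappa$, and Proposition~\ref{prop:union} gives $|b(g)|\geq\kappa/(2L)$.

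By~\eqref{eq:ui}, there is a constant $D$ such that $\sum_v(w_n(v)-D)_+\leq\beta\kappa n/(4L^2)$ with high probability. Then
\[
\Big|\sum_{v=1}^n\min(w_n(v),D)\,g(v)\,\sigma_v\Big|\geq\frac{\beta\kappa n}{4L}\, .
\]
The algorithm outputs independent signs $\hat\sigma_v$ with means $\min(w_n(v),D)g(v)/(DL)\in[-1,1]$. By Hoeffding's inequality, $\ov(\hat\sigma)\geq\beta\kappa/(5DL^2)$ with high probability.
\end{proof}

Both propositions use the fact that tips are young.

\begin{lemma}\label{lem:tips}
The probability $\pi_r$ that the root of $\T$ is a tip is positive. Conditionally on this event, the birth times of $o$ and $\pa_1(o)$ tend to $1$ in probability as $r\to\infty$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tips}]
Let $a_0>\dots>a_r$ be the birth times along the chain of $o$. Before conditioning, $a_0$ is uniform, the ratios $a_i/a_{i-1}$ have density $(1-\chi)x^{-\chi}$ on $(0,1)$, and all these variables are independent. Given them, $o$ is a tip with probability $a_0^{\chi\alpha}\prod_{i=1}^ra_i^{\chi(\alpha+1)}$. After conditioning, $a_0$ and $a_1/a_0$ therefore have densities proportional to $x^{\chi\alpha+r\chi(\alpha+1)}$ and $x^{-\chi+r\chi(\alpha+1)}$, respectively.
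\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:signal}]
Choose $p<\lambda^2$ and $\theta_0>0$ such that $p(1-\theta_0)>\lambda_c^2$. Let $c_1$ be given by Proposition~\ref{prop:growth}$(ii)$ for the parameter $p(1-\theta_0)$, and set $c=p^2c_1^2/4$. By Lemma~\ref{lem:tips}, there is $r_0$ such that, for $r\geq r_0$ and given that $o$ is a tip, $\pa_1(o)$ is born after time $1/2$ with probability at least $1/2$.

The quantities $\ind_{\{t\in\cH\}}$, $f(t)$ and $f(\pa_2(t))$ are bounded functions of a marked ball of fixed radius around $t$. By~\eqref{eq:lln}, the averages in the statement converge to the corresponding expectations in $\T$, conditioned on $o\in\cH$. We work under this conditioning. Write $v=\pa_2(o)$, and let $\T^-$ be the forest left after removing the withheld edges.

We first show that $o$ and $v$ are both good with probability at least $c$. Let $v'=\pa_2(\pa_1(o))$. Given the birth times on the chain of $o$, the subtrees generated by $v$ and $v'$ are independent, and their laws are not affected by the conditioning. An edge of these subtrees can be withheld only if it is in slot $2$ of a vertex whose coin shows heads. Hence percolation with parameter $p$ on $\T^-$ dominates percolation with parameter $p(1-\theta_0)$ on the two subtrees. The two edges between $o$ and $v'$ are not withheld. Thus $o$ and $v$ both lie in infinite clusters with probability at least $p^2c_1^2/2=2c$.

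Let $\gamma(u)$ be the probability, given $\T^-$, that the cluster of $u$ is infinite. We have shown that $\E[\min(\gamma(o),\gamma(v))]\geq2c$, so this minimum is at least $c$ with probability at least $c$. In the ball around $u$, give an edge with far endpoint $w$ the capacity $p^{d(u,w)}$. By a union bound, every cut separating $u$ from the vertices at distance $\ell$ has capacity at least $\gamma(u)$. By the max-flow min-cut theorem, $u$ is good whenever $\gamma(u)\geq c$. This proves the claim.

Next, fix the tree and the coins, and let $u$ be good. Put
\[
F_k=\lambda^{-k}\sum_{d(u,w)=k}\mu_u(w)\,\sigma_w\, ,\qquad 0\leq k\leq\ell\, ,
\]
so that $F_0=\sigma_u$. Let $w^*$ be the neighbour of $w$ in the direction of $u$. By conservation of the flow and the definition of $B$,
\begin{align*}
F_k-F_{k-1}&=\lambda^{-k}\sum_{d(u,w)=k}\mu_u(w)\,(\sigma_w-\lambda\sigma_{w^*})\, ,\\
f(u)-F_\ell&=\lambda^{-\ell}\sum_{d(u,w)=\ell}\mu_u(w)\,\sigma_w\big(\eta^{-1}\ind_{\{w\in S\}}-1\big)\, .
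\end{align*}
Reveal the types level by level, and then $S$. Each of these sums consists of conditionally independent centred terms, so $\E[f(u)\,|\,\sigma_u]=\sigma_u$.

By~\eqref{eq:flow}, we have $\sum_{d(u,w)=k}\mu_u(w)^2\leq p^k/c$. Choose $\ell$ with $(p/\lambda^2)^\ell\leq\eta^2$. Hoeffding's lemma then shows that $f(u)-\sigma_u$ is sub-Gaussian with variance factor at most
\[
\frac1c\sum_{k=1}^{\ell}\Big(\frac p{\lambda^2}\Big)^k+\frac1{c\eta^2}\Big(\frac p{\lambda^2}\Big)^\ell\leq\frac1{c\,(1-p/\lambda^2)}\, .
\]
Hence $\E[f(u)^4]\leq\Lambda/3$ for a constant $\Lambda$ that does not depend on $r,\theta,\eta$. If $u$ is not good, then $f(u)=0$. This gives the second inequality of the proposition.

Finally, $o$ and $v$ lie in different components of $\T^-$. Given the tree, the coins, $\sigma_o$ and $\sigma_v$, the variables $f(o)$ and $f(v)$ are therefore independent. It follows that $\E[f(o)]=\E[f(v)]=0$ and
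\[
\E[f(o)f(v)]=\lambda\,\P(o\text{ and }v\text{ are good})\, .
\]
The limit of $\Sc(f)$ is thus at least $|\lambda|c$.
\end{proof}

It remains to carry out the union bound. The withheld edges have influenced the later growth of the graph, so their conditional law must first be compared with a simpler one.

\begin{proof}[Proof of Proposition~\ref{prop:union}]
In this proof, $C$ and the implicit constants depend only on $(m,\delta,\lambda)$. Let $\zeta\in(0,1/2)$ be small. By Lemma~\ref{lem:tips}, choose $r\geq r_0$ such that, given that $o$ is a tip, it is born before time $1-\zeta$ with probability less than $\zeta$. Let $\theta\leq\min(\theta_0,\zeta/r)$, to be decreased below, and let
\[
\cH'=\{t\in\cH\,:\,t>(1-\zeta)n\}\, .
\]
Let $\cG$ be the $\sigma$-field generated by $\sigma$, $S$, $\cH$ and the time-labelled graph without the endpoints $(v_t)_{t\in\cH'}$. The set $\cC$ is $\cG$-measurable.

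For $y=(y_t)_{t\in\cH'}$, let $G(y)$ be the graph with these endpoints. For $t\in\cH'$, let $A_t$ be the set of nodes $v<t$ that are neither on the chain of an element of $\cH$ nor equal to $\pa_j(t)$ for some $j\neq2$. The sets $A_t$ are $\cG$-measurable. All elements of $\cH$ are tips of $G(y)$ if and only if $y_t\in A_t$ for all $t\in\cH'$, in which case we call $y$ \emph{admissible}.

By~\eqref{eq:lln},~\eqref{eq:ui} and Lemma~\ref{lem:balance}, if $\varepsilon_n\to0$ slowly enough, then the following $\cG$-measurable conditions hold with high probability:
\begin{itemize}
\item $\theta\pi_rn/2\leq|\cH|\leq2\theta n$, $\ |\cH\setminus\cH'|\leq\zeta|\cH|$ and $|S|+1\leq2\eta n$;
\item for some admissible $y^0$, the configuration $(\sigma,G(y^0))$ satisfies $\cB_n$, has largest weight at most $\varepsilon_nn$, and has at most $\varepsilon_nn$ nodes with a repeated parent.
\end{itemize}
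We assume them from now on.

\medskip\noindent\emph{A simpler law.}
Let $w^\circ(v)=w_n(v)-|\{t\in\cH':v_t=v\}|$, which is $\cG$-measurable. Let $Q$ be the law under which the $y_t$ are drawn in increasing order of $t$, with
\[
Q\big(y_t=v\,|\,(y_s)_{s<t}\big)=\frac{\widetilde w_t(v)(1+\lambda\sigma_t\sigma_v)}{N_t}\, ,\qquad\widetilde w_t(v)=\big(w^\circ(v)+|\{s<t:y_s=v\}|\big)\ind_{\{v\in A_t\}}\, ,
\]
where $N_t$ is the normalising constant.

The nodes $v\geq t$ have total weight $O(\zeta n)$, since all edges pointing to them come from such nodes. The chains of $\cH$ have total weight $O(r\theta n)=O(\zeta n)$, and the other parents of $t$ have total weight $o(n)$. Hence $\widetilde w_t$, $w^\circ$ and the weights of $G(y^0)$ are within $O(\zeta n)$ of one another in $\ell^1$ norm. Using $\cB_n$, we get $N_t=\beta n(1+O(\zeta))$ and, for every $g\in\cC$,
\begin{equation}\label{eq:mean}
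\E_Q\big[g(y_t)\,|\,(y_s)_{s<t}\big]=a^\circ(g)+\lambda\sigma_t\,b^\circ(g)+O(L\zeta)\, ,
\end{equation}
where
\[
a^\circ(g)=\frac1{\beta n}\sum_vw^\circ(v)g(v)\qquad\text{and}\qquad b^\circ(g)=\frac1{\beta n}\sum_vw^\circ(v)g(v)\sigma_v\, .
\]
Note that $a^\circ(g)$ does not depend on $t$. This is what we gain by withholding only young edges.

\medskip\noindent\emph{Comparison with the true law.}
Let $\Pi^*(G)$ be defined as $\Pi(G)$, except that the weights are updated after each edge instead of after each node. The factors of $\Pi^*$ that belong to a given target form a rising factorial. Thus, as a function of admissible $y$, the product $\Pi^*(G(y))$ is proportional to $\prod_t\widetilde w_t(y_t)$. Let $\tau(y)$ be the number of tips of $G(y)$. By~\eqref{eq:likelihood} and the definition of $\cH$, the ratio $\P((v_t)_{t\in\cH'}=y\,|\,\cG)/Q(y)$ is proportional to
\begin{equation}\label{eq:ratio}
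\Big(\prod_{t\in\cH'}N_t\Big)\cdot\frac{\Pi(G(y))}{\Pi^*(G(y))}\cdot e^{-\Psi(\sigma,G(y))}\cdot(1-\theta)^{\tau(y)}\, .
\end{equation}
We bound the oscillation of the logarithm of each factor over admissible $y$.
\begin{enumerate}
\item Each $N_t$ is of order $n$ and varies by at most $2|\cH|$. The first factor contributes $O(|\cH|^2/n)=O(\theta|\cH|)$.
\item The factors of $\Pi$ and $\Pi^*$ differ only at nodes with a repeated parent, and there by bounded ratios. These nodes are the same for all admissible $y$. The second factor contributes $o(n)$.
\item We compare $G(y)$ with $G(y^0)$ by Lemma~\ref{lem:stable}, with $a=1/2$ and $k=2|\cH|$. The third factor contributes $O(\theta|\cH|)+o(n)$.
\item If a tip of $G(y)$ is not a tip of $G(y')$, then its chain contains a node whose number of incoming edges differs in the two graphs. There are at most $2|\cH|$ such nodes, and the chains of distinct tips are disjoint. Thus $|\tau(y)-\tau(y')|\leq2|\cH|$, and the last factor contributes $O(\theta|\cH|)$.
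\end{enumerate}
Both laws are probability measures on the admissible vectors, so their ratio is at most $1$ at some point. Therefore, for all $y$,
\begin{equation}\label{eq:compare}
\P\big((v_t)_{t\in\cH'}=y\,|\,\cG\big)\leq e^{C\theta|\cH|+o(n)}\,Q(y)\, .
\end{equation}
We now fix $\theta$ small enough that $C\theta\leq\zeta^2/64$.

\medskip\noindent\emph{One candidate.}
Fix $g\in\cC$ and let $h(t)=g(t)-|\cH|^{-1}\sum_{s\in\cH}g(s)$. Then $|h|\leq2L$, $\langle h(t)\rangle=0$ and $\Sc(g)=\sgn(\lambda)\langle h(t)g(v_t)\rangle$. Under $Q$, the sum
\[
\sum_{t\in\cH'}h(t)\Big(g(y_t)-\E_Q\big[g(y_t)\,|\,(y_s)_{s<t}\big]\Big)
\]
is a martingale with increments bounded by $4L^2$. By Azuma's inequality, its absolute value exceeds $\zeta L^2|\cH|$ with $Q$-probability at most $2e^{-\zeta^2|\cH|/32}$. By~\eqref{eq:compare}, the true endpoints fall in this event with conditional probability at most
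\begin{equation}\label{eq:single}
\exp\big(-\zeta^2\theta\pi_rn/128+o(n)\big)\, .
\end{equation}
Outside this event,~\eqref{eq:mean} and the bound $|\cH\setminus\cH'|\leq\zeta|\cH|$ give
\[
\big\langle h(t)g(v_t)\big\rangle=a^\circ(g)\,\langle h(t)\rangle+\lambda\,b^\circ(g)\,\langle h(t)\sigma_t\rangle+O(L^2\zeta)\, .
\]
The first term vanishes, and $b^\circ(g)=b(g)+O(L\theta)$. Hence $\Sc(g)\leq2L|b(g)|+CL^2\zeta$, and we choose $\zeta$ at the outset so that $CL^2\zeta\leq\kappa$.

\medskip\noindent\emph{All candidates.}
The vector $[Bz]$ is determined by which of the $2L^2n$ inequalities $\pm(Bz)_u\geq j/L$ hold, where $u$ is a node and $1\leq j\leq L^2$. These inequalities are affine in $z\in\R^S$, so the resulting set system has Vapnik--Chervonenkis dimension at most $|S|+1$. By Sauer's lemma,
\[
|\cC|\leq\Big(\frac{2eL^2n}{|S|+1}\Big)^{|S|+1}\leq\Big(\frac{eL^2}\eta\Big)^{2\eta n}\, .
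\]
None of $\zeta,r,\theta$ depends on $\eta$. We may therefore choose $\eta$ so that $2\eta\log(eL^2/\eta)<\zeta^2\theta\pi_r/128$. The sum of~\eqref{eq:single} over $g\in\cC$ then tends to $0$, which concludes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABBP} N.~Antunes, S.~Banerjee, S.~Bhamidi, and V.~Pipiras. Attribute network models, stochastic approximation and network sampling. \emph{Ann. Appl. Probab.} 36, 2026.

\bibitem{BMNN} J.~Banks, C.~Moore, J.~Neeman, and P.~Netrapalli. Information-theoretic thresholds for community detection in sparse networks. In \emph{COLT}, 2016.

\bibitem{BA} A.-L. Barab\'asi and R.~Albert. Emergence of scaling in random networks. \emph{Science} 286, 1999.

\bibitem{BBC} A.~Ben-Hamou, N.~Broutin, and C.~Cazaux. Sublinear multi-type preferential attachment. arXiv:2611.06904, 2026.

\bibitem{BV} A.~Ben-Hamou and V.~Velona. Inference in balanced community modulated recursive trees. arXiv:2305.15206, 2023.

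\bibitem{BBCS} N.~Berger, C.~Borgs, J.~T. Chayes, and A.~Saberi. Asymptotic behavior and distributional limits of preferential attachment graphs. \emph{Ann. Probab.} 42, 2014.

\bibitem{BFFN} S.~Bhamidi, R.~Fan, N.~Fraiman, and A.~Nobel. Community modulated recursive trees and population dependent branching processes. \emph{Random Structures Algorithms} 60, 2022.

\bibitem{CW} M.~Charikar and A.~Wirth. Maximizing quadratic programs: extending Grothendieck's inequality. In \emph{FOCS}, 2004.

\bibitem{CX} H.~Crane and M.~Xu. Root and community inference on the latent growth process of a network. \emph{J. R. Stat. Soc. Ser. B} 86, 2024.

\bibitem{DKMZ} A.~Decelle, F.~Krzakala, C.~Moore, and L.~Zdeborov\'a. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. \emph{Phys. Rev. E} 84, 2011.

\bibitem{DDNS} J.~Ding, T.~d'Orsi, R.~Nasser, and D.~Steurer. Robust recovery for stochastic block models. In \emph{FOCS}, 2021.

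\bibitem{EKPS} W.~Evans, C.~Kenyon, Y.~Peres, and L.~J. Schulman. Broadcasting on trees and the Ising model. \emph{Ann. Appl. Probab.} 10, 2000.

\bibitem{GHHR} A.~Garavaglia, R.~S. Hazra, R.~van der Hofstad, and R.~Ray. Universality of the local limit of preferential attachment models. arXiv:2212.05551, 2022.

\bibitem{HS} B.~Hajek and S.~Sankagiri. Community recovery in a preferential attachment graph. \emph{IEEE Trans. Inform. Theory} 65, 2019.

\bibitem{HHR} R.~S. Hazra, R.~van der Hofstad, and R.~Ray. Percolation on preferential attachment models. arXiv:2312.14085, 2023.

\bibitem{HopS} S.~B. Hopkins and D.~Steurer. Efficient Bayesian estimation from few samples: community detection and related problems. In \emph{FOCS}, 2017.

\bibitem{JM} S.~Janson and E.~Mossel. Robust reconstruction on trees is determined by the second eigenvalue. \emph{Ann. Probab.} 32, 2004.

\bibitem{Jordan} J.~Jordan. Geometric preferential attachment in non-uniform metric spaces. \emph{Electron. J. Probab.} 18, 2013.

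\bibitem{KMS} V.~Kanade, E.~Mossel, and T.~Schramm. Global and local information in clustering labeled block models. \emph{IEEE Trans. Inform. Theory} 62, 2016.

\bibitem{Lyons} R.~Lyons. Random walks and percolation on trees. \emph{Ann. Probab.} 18, 1990.

\bibitem{Massoulie} L.~Massouli\'e. Community detection thresholds and the weak Ramanujan property. In \emph{STOC}, 2014.

\bibitem{MRW} S.~Mohanty, P.~Raghavendra, and D.~X. Wu. Robust recovery for stochastic block models, simplified and generalized. In \emph{STOC}, 2024.

\bibitem{MNS1} E.~Mossel, J.~Neeman, and A.~Sly. Reconstruction and estimation in the planted partition model. \emph{Probab. Theory Related Fields} 162, 2015.

\bibitem{MNS2} E.~Mossel, J.~Neeman, and A.~Sly. A proof of the block model threshold conjecture. \emph{Combinatorica} 38, 2018.

\bibitem{SMGS} J.~K. Sreedharan, A.~Magner, A.~Grama, and W.~Szpankowski. Inferring temporal information from a snapshot of a dynamic network. \emph{Sci. Rep.} 9, 2019.

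\bibitem{WX} J.~Wang and M.~Xu. Community detection on a randomly growing network. arXiv:2606.07447, 2026.

\end{thebibliography}

\end{document}
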